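\documentclass[reqno,12pt]{amsart}

\usepackage{amsmath, amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\CF}{{\mathcal F}}
\newcommand{\CL}{{\mathcal L}}
\newcommand{\CM}{{\mathcal M}}
\newcommand{\CS}{{\mathcal S}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\tc}{\tilde{c}}
\newcommand{\db}{\bar{\partial}}
\newcommand{\lm}{\lambda}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Light modules and finiteness theorems]
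{Light modules and finiteness theorems for rational vertex operator algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{vertex operator algebra, modular tensor category, conformal weight,
congruence subgroup, spectral gap}

\subjclass[2020]{Primary 17B69; Secondary 11F37, 11F72, 18M20}

\begin{abstract}
Call an irreducible module for a strongly rational vertex operator algebra of
central charge $c$ light if its conformal weight is less than $(c-1)/24$.
Assume that all irreducible modules but the vacuum have positive weight.
We prove that if $1 < c \le C$ and the light modules have at most $n$ distinct
weights, then there are only finitely many possibilities for $c$ and for the
modular tensor category. No bound on the number of irreducible modules is assumed.
For arbitrary strongly rational vertex operator algebras, we prove that a bound on
one value of the diagonal partition function leaves only finitely many
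possibilities for the characters and the category.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A classification of rational vertex operator algebras has to start from some
finiteness condition. A bound on the central charge is not enough, and one
usually bounds the number of irreducible modules as well. We ask whether the
second bound can be replaced by a condition on the modules of small conformal
weight alone.

The parafermion vertex operator algebras illustrate the problem. The central
charge $2(k-1)/(k+2)$ of $K(\mathfrak{sl}_2,k)$ is less than $2$, whereas there
are $k(k+1)/2$ irreducible modules and the fusion algebra has a symmetry of order
$k$. Lam and Yamada \cite{LY} constructed involutions from the modules on which
this symmetry is trivial, the modules of $\sigma$-type. Their conformal weights
are $j(j+1)/(k+2)$, so more and more of them lie near the vacuum as $k$ grows.
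We shall see that a proliferation of low weights is unavoidable whenever the
central charge is greater than $1$ and bounded, and the number of irreducible
modules is not.

Let $V$ be a strongly rational vertex operator algebra of central charge $c$.
We call $V$ positive if every irreducible module other than $V$ has positive
conformal weight. This is the case if the irreducible modules are unitary.
The pair of $c$ and the modular tensor category $\CC(V)$ of $V$-modules is the
genus of $V$ \cite{Hohn}. We call an irreducible module light if its conformal
weight is less than $(c-1)/24$, and write $\ell(V)$ for the number of distinct
conformal weights of light modules.

Our main result is that \emph{for any $C$ and $n$, the positive strongly rational
vertex operator algebras $V$ with $1 < c \le C$ and $\ell(V) \le n$ fall into
finitely many genera} (Theorem \ref{thm:main}). Nothing is assumed about the
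number of irreducible modules, the multiplicities of the light weights, or the
dimensions of the weight spaces. In particular, outside finitely many genera,
every such algebra with $1 < c \le C$ has a module of weight strictly between $0$
and $(c-1)/24$. The result has a quantitative counterpart: for every irreducible
module, of weight $h$, the denominator of $h - c/24$ is at most
$A(C)\,\ell(V)^{20}$ (Theorem \ref{thm:denominator}). Both statements fail at $c = 1$.

There is also a theorem without positivity and without the condition $c > 1$.
If the effective central charge and the number of states of weight at most $c/24$
are bounded, then the irreducible characters and $\CC(V)$ range over a finite set
(Theorem \ref{thm:characters}). Consequently, the value at $\tau = \sqrt{-1}$ of
the diagonal partition function behaves like a height: below any bound there are
only finitely many genera and systems of characters (Corollary \ref{cor:height}).

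Positive strongly rational vertex operator algebras have been classified for
$c < 1$, see \cite{DL}, and recently for $c = 1$ \cite{CGG, GR, Xu}.
For $c > 1$, the classification results \cite{MMS, MR, Rayhaun, TW} assume a small
number of irreducible modules or characters. The closest general result known to
us is the rank-finiteness theorem \cite{BNRW}, which says that there are finitely
many modular tensor categories with a given number of simple objects.
We use that theorem in the last step; the point of the present paper is to bound
the number of simple objects.

Compactness or finiteness of conformal field theories with bounded central charge
and a spectral gap was proposed by Kontsevich and Soibelman \cite{KS} and by
Acharya and Douglas \cite{AD}. Theorem \ref{thm:main} is a statement of this kind
for rational chiral theories and the gap $(c-1)/24$. The same number appears in
the modular bootstrap \cite{CLWY, PQR}, but the results there concern theories
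with no currents beyond the Virasoro algebra and do not apply to rational theories.

The proofs rest on a theorem about modular forms of weight $0$ or $1/2$.
If such a form takes values in an irreducible congruence representation of level
$N$ and has a pole of bounded order, then the number of its polar terms is at
least a constant times $N^{1/20}$ (Theorem \ref{thm:poles}).
We cut off the pole and estimate the $L^2$-norm of the resulting function in two ways.
The spectral gap of the Laplacian bounds it from above. A form with few polar
terms has a large norm near the real axis, and the decay of matrix coefficients
turns this into a contradictory bound from below.

Several ingredients have a history. The congruence property of the characters
is due to \cite{Bantay, DLN, NS}. Multiplying characters by the Dedekind eta
function to obtain forms of weight $1/2$ goes back to Kiritsis \cite{Kiritsis},
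see also \cite{ES}. That polar parts are subject to linear constraints is
well known \cite{BG, Borcherds}. Selberg's eigenvalue bound has been used to prove
finiteness theorems for modular curves and arithmetic groups
\cite{Abramovich, LMR, Zograf}. Our estimate of matrix coefficients is an
analogue of Kloosterman's elementary bound for his sums.

We do not prove that a genus contains only finitely many isomorphism classes of
vertex operator algebras, nor that $(c-1)/24$ can be replaced by an arbitrary
positive number. The exponent $20$ is not optimized; it cannot be less than $2$.

The sections are arranged in the following way.
Section \ref{sec:preliminaries} gathers the known results that we need.
In Section \ref{sec:coefficients}, we estimate matrix coefficients of congruence
representations. The theorem on polar terms is proved in Section \ref{sec:poles},
and the finiteness theorems in Section \ref{sec:finiteness}.
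Section \ref{sec:examples} treats parafermion algebras, lattice algebras, and
orbifolds of holomorphic vertex operator algebras.

\section{Preliminaries}\label{sec:preliminaries}

Let $\HH$ be the upper half plane. We write $\tau = x + \sqrt{-1}\,y \in \HH$,
$\ee(z) = \exp(2\pi\sqrt{-1}z)$, $q^\lm = \ee(\lm\tau)$, and
$\db = \partial/\partial\bar{\tau}$. Let $\Gamma = SL_2(\Z)$, and set
\[
  S = \begin{pmatrix} 0 & -1\\ 1 & 0 \end{pmatrix}, \qquad
  T = \begin{pmatrix} 1 & 1\\ 0 & 1 \end{pmatrix}, \qquad
  \Gamma_\infty = \{ \pm T^m \mid m \in \Z \}.
\]
The entries of a matrix $\gamma$ are denoted by
$a_\gamma$, $b_\gamma$, $c_\gamma$, $d_\gamma$, so that
\begin{equation}\label{eq:conjugate}
  \gamma T^m \gamma^{-1} =
  \begin{pmatrix}
  1 - a_\gamma c_\gamma m & a_\gamma^2 m\\
  -c_\gamma^2 m & 1 + a_\gamma c_\gamma m
  \end{pmatrix}.
\end{equation}
Let $\CF = \{ \tau \in \HH \mid |x| \le 1/2,\ |\tau| \ge 1 \}$.
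Hermitian inner products are linear in the first variable.

\subsection{Congruence representations}\label{subsec:congruence}

By a congruence representation we mean a unitary representation $\rho$ of $\Gamma$
on a finite dimensional Hilbert space $E$ whose kernel contains a principal
congruence subgroup $\Gamma(M)$. Its level is the order of $\rho(T)$.
The next lemma is Wohlfahrt's theorem \cite{Wohlfahrt}. We recall the argument,
since we need it for $SL_2(\Z)$ rather than $PSL_2(\Z)$.

\begin{lemma}\label{lem:level}
If $\rho$ is a congruence representation of level $N$, then
$\Gamma(N) \subset \Ker\rho$.
\end{lemma}

\begin{proof}
Let $\Gamma(M) \subset \Ker\rho$, so $N$ divides $M$. The kernel contains all
conjugates of $T^N$. Let $\gamma \in \Gamma(N)$. After multiplying by a power of
$T^N$, we may assume that $a_\gamma$ is coprime to $M$. Multiplication by lower and
upper triangular unipotent elements of $\Gamma(N)$ then takes $\gamma$ to
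$\mathrm{diag}(a_\gamma, a_\gamma^{-1})$ modulo $M$. Thus $\rho(\gamma)$ depends
only on $a_\gamma$. By \eqref{eq:conjugate}, some conjugate of $T^{a_\gamma - 1}$
has upper left entry $a_\gamma$. Hence $\rho(\gamma) = 1$.
\end{proof}

For $N \ge 1$ and $\mu > 0$, let $\CM(N,\mu)$ be the space of
$\Gamma(N)$-invariant holomorphic functions $f$ on $\HH$ such that, for every
$\gamma \in \Gamma$, the Fourier expansion of $f(\gamma\tau)$ involves only powers
$q^\lm$ with $\lm \ge -\mu$. Let $\CL(N,\mu)$ be the subgroup of those $f$ for
which the Fourier coefficients of $f(\tau)$ are integers.

\begin{lemma}\label{lem:lattice}
$\CM(N,\mu)$ is finite dimensional, and $\CL(N,\mu)$ is a finitely generated
discrete subgroup of it.
\end{lemma}

\begin{proof}
A nonzero $f \in \CM(N,\mu)$ has a bounded number of poles on the compact modular
curve of level $N$, so its order of vanishing at $\infty$ is bounded. Hence finitely
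many Fourier coefficients define an injective linear map $\CM(N,\mu) \to \C^m$.
It takes $\CL(N,\mu)$ into $\Z^m$.
\end{proof}

\subsection{Characters of strongly rational vertex operator algebras}
\label{subsec:characters}

A vertex operator algebra is strongly rational if it is simple, self-dual, rational,
$C_2$-cofinite, and of CFT-type. Let $V$ be such an algebra with central charge $c$.
Let $M^0 = V, M^1, \ldots, M^{r-1}$ be its irreducible modules, and $h_i$ the
conformal weight of $M^i$. The effective central charge is
$\tc = c - 24 \min_i h_i$. Set
\[
  \chi_i(\tau) = \tr_{M^i} q^{L(0) - c/24}, \qquad
  X_V = (\chi_0, \ldots, \chi_{r-1})^t.
\]
We use the following facts.

(1) The numbers $c$ and $h_i$ are rational \cite{DLM}. The $\chi_i$ are holomorphic on
$\HH$, and there is a representation $\rho_V$ of $\Gamma$ on $\C^r$ such that
$X_V(\gamma\tau) = \rho_V(\gamma) X_V(\tau)$ \cite{Zhu}. The matrix $\rho_V(T)$ is
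diagonal with entries $\ee(h_i - c/24)$. We write $\rho_V(S) = (S_{ij})$.

(2) $\rho_V$ is unitary for the standard inner product, and it is a congruence
representation \cite{DLN}.

(3) $\CC(V)$ is a modular tensor category \cite{Huang} with global dimension
$S_{00}^{-2}$, see \cite{DLN}. The global dimension of a fusion category is an
algebraic number all of whose conjugates are real and at least $1$
\cite[Theorem 2.3]{ENO}. Thus every conjugate of $S_{00}$ has absolute value at
most $1$.

(4) If $V$ is positive, that is, $h_i > 0$ for $i \ne 0$, then $\tc = c$ and
$S_{i0} \ge S_{00} > 0$ for all $i$ \cite{DJX}. Since $\sum_i S_{i0}^2 = 1$, we have
\begin{equation}\label{eq:rank}
  r \le S_{00}^{-2}.
\end{equation}

(5) Up to equivalence, there are only finitely many modular tensor categories with
a given number of simple objects \cite{BNRW}.

\subsection{Spectral gaps in weights $0$ and $1/2$}\label{subsec:gap}

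Let $w \in \{0, 1/2\}$ and $\vartheta(\tau) = \sum_{m \in \Z} q^{m^2}$. For $M$
divisible by $4$, let $L^2_w(M)$ be the Hilbert space of functions $f$ on $\HH$
such that $f/\vartheta^{2w}$ is $\Gamma_1(M)$-invariant and
$|f|^2 y^{w-2}dx\,dy$ is integrable on $\Gamma_1(M) \backslash \HH$. The operator
\[
  D_w f = -4 y^{2-w} \frac{\partial}{\partial\tau} \big( y^w \db f \big)
\]
is essentially self-adjoint on the smooth functions with compact support modulo
$\Gamma_1(M)$. Multiplication by $y^{w/2}$ transforms it into
$\Delta_w - \frac{w}{2}(1 - \frac{w}{2})$, where $\Delta_w$ is the usual
nonnegative Laplacian of weight $w$. We quote the following theorem.

\begin{theorem}\label{thm:gap}
The spectrum of $D_w$ on $L^2_w(M)$ is contained in $\{0\} \cup [3/64, \infty)$.
The kernel of $D_w$ is the space of holomorphic modular forms of weight $w$ in
$L^2_w(M)$.
\end{theorem}

For $w = 0$, this follows from Selberg's bound $3/16$ \cite{Selberg}. For $w = 1/2$,
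it says that the spectrum of $\Delta_{1/2}$, apart from the eigenvalue $3/16$
of the holomorphic forms, lies in $[15/64,\infty)$. This is deduced from Selberg's
bound by the Shimura correspondence \cite{GS, Sarnak}. See \cite[Section 3]{TT}
for an account which includes the residual spectrum.

Let $\eta$ be the Dedekind eta function, and set
$J(\gamma,\tau) = \eta(\gamma\tau)^{2w}/\eta(\tau)^{2w}$. Then
$|J(\gamma,\tau)| = |c_\gamma\tau + d_\gamma|^w$ and $J(T,\tau) = \ee(w/12)$.
Let $\rho$ be a congruence representation on $E$. A function $\Phi : \HH \to E$
is said to be of type $(w,\rho)$ if
\[
  \Phi(\gamma\tau) = J(\gamma,\tau)\rho(\gamma)\Phi(\tau)
  \quad \text{for} \ \gamma \in \Gamma.
\]
For such a function, $|\Phi|^2 y^w$ is $\Gamma$-invariant, and we set
\[
  \|\Phi\|^2 = \int_\CF |\Phi(\tau)|^2 y^{w-2}\,dx\,dy.
\]

\begin{lemma}\label{lem:poincare}
Let $\Phi$ be a smooth function of type $(w,\rho)$ which is holomorphic and bounded
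for $y > 2$. Then there is a holomorphic function $H$ of type $(w,\rho)$, bounded
for $y > 2$, such that
\[
  \|\Phi - H\|^2 \le \frac{64}{3} \int_\CF 4|\db\Phi|^2 y^w\,dx\,dy.
\]
\end{lemma}

\begin{proof}
Choose $M$ divisible by $24$ with $\Gamma(M) \subset \Ker\rho$. For
$\gamma \in \Gamma_1(M^2)$, we have $M \cdot \gamma\tau = \gamma'(M\tau)$ with
$\gamma' \in \Gamma(M)$. Moreover, $\eta(M\tau)/\vartheta(\tau)$ is
$\Gamma_1(M^2)$-invariant, since $\eta(24\tau)$ is a modular form of weight $1/2$
and level $576$. Hence $\Psi(\tau) \mapsto \Psi(M\tau)$ maps the square integrable
functions of type $(w,\rho)$ into $L^2_w(M^2) \otimes E$. This map is a constant
multiple of an isometry, and it commutes with $D_w$. It takes approximate
eigenfunctions to approximate eigenfunctions. Therefore, the conclusions of
Theorem \ref{thm:gap} hold for $D_w$ on functions of type $(w,\rho)$.

Since $w < 1$, the function $\Phi$ is square integrable. The restriction of
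$\db\Phi$ to $\CF$ has compact support. So $\Phi$ lies in the domain of $D_w$, and
integration by parts gives
$\la D_w\Phi, \Phi \ra = \int_\CF 4|\db\Phi|^2 y^w dx\,dy$.
Take $H$ to be the orthogonal projection of $\Phi$ to the kernel of $D_w$.
\end{proof}

\section{Matrix coefficients of congruence representations}\label{sec:coefficients}

This section shows that, in an irreducible congruence representation of large level,
an element outside $\Gamma_\infty$ with small lower left entry moves each
eigenvector of $T$ to a vector almost orthogonal to all eigenvectors of $T$.

We use a standard form of Bessel's inequality. For vectors $u, u_1, \ldots, u_s$
in a Hilbert space,
\begin{equation}\label{eq:bessel}
  \sum_{j=1}^s |\la u, u_j \ra|^2
  \le |u|^2 \max_i \sum_{j=1}^s |\la u_i, u_j \ra|.
\end{equation}
Indeed, the best constant is the largest eigenvalue of the Gram matrix of the $u_j$,
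and this is at most the largest absolute row sum.
Let $\varphi$ be Euler's function and $\sigma_0(N)$ the number of divisors of $N$.

\begin{lemma}\label{lem:dimension}
An irreducible congruence representation $\rho$ of level $N$ has dimension at least
$\varphi(N)/(2\sigma_0(N))$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:level}, $\rho$ is a tensor product of irreducible representations
$\rho_p$ of the groups $SL_2(\Z/p^e\Z)$, where $p^e$ exactly divides $N$.
The order of $\rho_p(T)$ is $p^e$, so it has an eigenvalue of order $p^e$.
Thus $\rho(T)$ has an eigenvalue $\zeta$ of order $N$.
For $s \in (\Z/N\Z)^\times$, the elements $T$ and $T^{s^2}$ are conjugate in
$SL_2(\Z/N\Z)$ by a diagonal matrix. Hence $\zeta^{s^2}$ is also an eigenvalue.
The number of square roots of $1$ modulo $N$ is at most $2\sigma_0(N)$, and the
assertion follows.
\end{proof}

\begin{proposition}\label{prop:decay}
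There is an absolute constant $A_1$ with the following property.
Let $\rho$ be an irreducible congruence representation of level $N$, and let
$u$ and $v$ be eigenvectors of $\rho(T)$ of norm $1$. Then
\[
  |\la \rho(\gamma)u, v \ra| \le A_1 |c_\gamma| N^{-1/5}
  \quad \text{for} \ \gamma \in \Gamma \ \text{with} \ c_\gamma \ne 0.
\]
\end{proposition}

\begin{proof}
Set $G = SL_2(\Z/N\Z)$, $U = \la T \ra \subset G$, and $d = \dim\rho$.
Let $\epsilon = |\la \rho(\gamma)u, v \ra|$, $P = \gamma T \gamma^{-1}$, and
$b(g) = |\la \rho(g)v, v \ra|$ for $g \in G$. In the sums below, $j$ runs over
$\Z/N\Z$.

The vector $\rho(\gamma)u$ is an eigenvector of $\rho(P)$, so
$|\la \rho(\gamma)u, \rho(P^j)v \ra| = \epsilon$ for all $j$.
By \eqref{eq:bessel}, we obtain
\begin{equation}\label{eq:first}
  N\epsilon^2 \le \sum_j b(P^j).
\end{equation}

The function $b$ is constant on each double coset $UgU$, and so is the lower left
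entry. The lower left entry of $P^j$ is $-c_\gamma^2 j$. Hence a double coset contains
$P^j$ for at most $c_\gamma^2$ values of $j$.
Next, suppose $g T^m g^{-1} \in U$. Then $a_g c_g m = c_g^2 m = 0$ by
\eqref{eq:conjugate}, so $c_g m = (a_g d_g - b_g c_g)c_g m = 0$ in $\Z/N\Z$.
Thus $|UgU| \ge N^2/\gcd(c_g,N)$. In particular,
\[
  |U P^j U| \ge \frac{N^2}{c_\gamma^2 \gcd(j,N)}.
\]
Schur orthogonality gives $\sum_{g \in G} b(g)^2 = |G|/d \le N^3/d$. Therefore,
\[
  \sum_j \frac{b(P^j)^2}{\gcd(j,N)} \le \frac{c_\gamma^4 N}{d}.
\]

Since $\sum_j \gcd(j,N) \le N\sigma_0(N)$, the Cauchy-Schwarz inequality and
\eqref{eq:first} imply that $\epsilon^4 \le c_\gamma^4 \sigma_0(N)/d$.
By Lemma \ref{lem:dimension}, we have
\[
  \epsilon \le |c_\gamma| \left( \frac{2\sigma_0(N)^2}{\varphi(N)} \right)^{1/4}.
\]
This proves the assertion, as $\sigma_0(N)^2/\varphi(N) = O(N^{-4/5})$.
\end{proof}

\section{Polar terms of modular forms of weights $0$ and $1/2$}\label{sec:poles}

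Let $w \in \{0,1/2\}$, and let $\rho$ be a congruence representation on $E$.
A weakly holomorphic form of type $(w,\rho)$ is a holomorphic function $F$ of
type $(w,\rho)$ with an expansion
\[
  F(\tau) = \sum_{\lm} a(\lm) q^\lm, \qquad a(\lm) \in E,
\]
in which $\lm$ is bounded from below. We have
\begin{equation}\label{eq:eigen}
  \rho(T) a(\lm) = \ee(\lm - w/12)\, a(\lm).
\end{equation}
In particular, $a(\lm)$ and $a(\lm')$ are orthogonal unless $\lm - \lm' \in \Z$.
We call $\lm$ a polar exponent of $F$ if $\lm < 0$ and $a(\lm) \ne 0$.
The purpose of this section is to prove the next theorem.

\begin{theorem}\label{thm:poles}
There is an absolute constant $A_0$ with the following property.
Let $w \in \{0,1/2\}$, let $\rho$ be an irreducible congruence representation of level
$N$, and let $F$ be a weakly holomorphic form of type $(w,\rho)$.
Suppose $F$ has exactly $n \ge 1$ polar exponents, all of which are at least $-\mu$.
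Then
\[
  N \le A_0\, e^{160\pi\mu}\, n^{20}.
\]
\end{theorem}

We fix $F$ as in the theorem. Choose a polar exponent $\lm_0$ for which
$\alpha = |a(\lm_0)|$ is maximal, and set
\[
  v = a(\lm_0)/\alpha, \qquad K = 128\, e^{8\pi\mu}, \qquad \delta = A_1 N^{-1/5}.
\]

\subsection{Truncation of the pole}\label{subsec:truncation}

Take a smooth function $\psi : (0,\infty) \to [0,1]$ such that $\psi = 0$ on $(0,1]$,
$\psi = 1$ on $[2,\infty)$, and $|\psi'| \le 2$. Let
$F^- = \sum_{\lm < 0} a(\lm) q^\lm$. It satisfies the transformation law of type
$(w,\rho)$ under $\Gamma_\infty$. So we can define
\begin{equation}\label{eq:R}
  R(\tau) = \sum_{\gamma \in \Gamma_\infty \backslash \Gamma}
  \psi(\im\gamma\tau)\, J(\gamma,\tau)^{-1} \rho(\gamma)^{-1} F^-(\gamma\tau).
\end{equation}
For each $\tau$, at most one coset satisfies $\im\gamma\tau > 1$. Hence $R$ is a smooth
function of type $(w,\rho)$. We have $R = \psi(y)F^-$ on $\CF$, and $R = 0$ on the
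line $y = 1$. Set
\[
  \Phi = F - R.
\]

\begin{lemma}\label{lem:norm}
After subtracting from $F$ a form of type $(w,\rho)$ without polar exponents, we have
$\|\Phi\|^2 \le K n \alpha^2$.
\end{lemma}

\begin{proof}
The function $\Phi$ is holomorphic and bounded for $y > 2$. On $\CF$, we have
$4|\db\Phi|^2 = \psi'(y)^2 |F^-|^2$. By \eqref{eq:eigen} and Parseval's identity,
\[
  \int_\CF 4|\db\Phi|^2 y^w\,dx\,dy
  = \sum_{\lm < 0} |a(\lm)|^2 \int_1^2 \psi'(y)^2 e^{-4\pi\lm y} y^w\,dy
  \le 6 e^{8\pi\mu} n\alpha^2.
\]
Take $H$ as in Lemma \ref{lem:poincare}. Replacing $F$ with $F - H$ does not change
$F^-$ or $R$, and it replaces $\Phi$ with $\Phi - H$.
\end{proof}

From now on, we assume that $F$ is normalized as in Lemma \ref{lem:norm}.

\subsection{Estimates near the real axis}\label{subsec:estimates}

By \eqref{eq:eigen}, the function $g(\tau) = \la \Phi(\tau), v \ra\, q^{-\lm_0}$ has
period $1$. Set
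\[
  B(y) = \int_0^1 g(x + \sqrt{-1}\,y)\,dx.
\]
If $\Phi$ were holomorphic, then $B$ would be constant. The next lemma says that it is
almost constant when $N$ is large.

\begin{lemma}\label{lem:constant}
$|B(y) - \alpha| \le K n \alpha \delta\, y^{-3/4}$ for $0 < y \le 1$.
\end{lemma}

\begin{proof}
Since $\Phi = F$ on the line $y = 1$, we have $B(1) = \alpha$. Since $g$ is periodic,
$B'(y) = -2\sqrt{-1} \int_0^1 \db g\,dx$. Moreover, $|q^{-\lm_0}| \le 1$. Thus
\[
  |B'(y)| \le 2 \max_x |\la \db R(x + \sqrt{-1}\,y), v \ra|.
\]

Suppose $y \le 1$ and $\db R(\tau) \ne 0$. Then the only term of \eqref{eq:R} which
contributes has $1 < \im\gamma\tau < 2$. In particular, $c_\gamma \ne 0$. From
$\im\gamma\tau = y/|c_\gamma\tau + d_\gamma|^2 \le 1/(c_\gamma^2 y)$, we obtain
\[
  |c_\gamma| \le y^{-1/2}, \qquad |c_\gamma\tau + d_\gamma|^2 \ge y/2.
\]
In that term, only the factor $\psi(\im\gamma\tau)$ is not holomorphic, and
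$|\db\, \psi(\im\gamma\tau)| \le |c_\gamma\tau + d_\gamma|^{-2}$.
The vectors $a(\lm)$ and $v$ are eigenvectors of $\rho(T)$.
So Proposition \ref{prop:decay} gives
\begin{align*}
  |\la \db R(\tau), v \ra|
  &\le |c_\gamma\tau + d_\gamma|^{-2-w}\, e^{4\pi\mu}
  \sum_{\lm < 0} |\la \rho(\gamma)^{-1} a(\lm), v \ra|\\
  &\le (2/y)^{5/4}\, e^{4\pi\mu}\, n\alpha\delta\, y^{-1/2}.
\end{align*}
Hence $|B'(y)| \le 6 e^{4\pi\mu} n\alpha\delta\, y^{-7/4}$. The assertion follows by
integration, as $8e^{4\pi\mu} \le K$.
\end{proof}

For $0 < t \le 1/2$, set
\[
  I(t) = \int_t^{2t} \!\! \int_0^1 |\la \Phi(\tau), v \ra|^2\, y^{w-2}\,dx\,dy.
\]
The strip over which we integrate meets many translates of $\CF$. Nevertheless,
$I(t)$ is not much larger than $\|\Phi\|^2$, because these translates see
almost orthogonal components of $\Phi$.

\begin{lemma}\label{lem:upper}
$I(t) \le (1 + 3\delta t^{-2})\, \|\Phi\|^2$.
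\end{lemma}

\begin{proof}
For $\tau \in \CF$, let $\CS(\tau)$ be a set of representatives of the cosets
$\Gamma_\infty\gamma$ with $\im\gamma\tau \ge t$. The sets $\gamma\CF$ tile
$\Gamma_\infty \backslash \HH$, and
\[
  |\la \Phi(\gamma\tau), v \ra|^2 (\im\gamma\tau)^w
  = |\la \Phi(\tau), \rho(\gamma)^{-1}v \ra|^2 y^w.
\]
Therefore,
\begin{equation}\label{eq:unfold}
  I(t) \le \int_\CF \sum_{\gamma \in \CS(\tau)}
  |\la \Phi(\tau), \rho(\gamma)^{-1}v \ra|^2\, y^{w-2}\,dx\,dy.
\end{equation}

Fix $\tau \in \CF$, so $y/t \ge 1$. Each $\gamma \in \CS(\tau)$ satisfies
$|c_\gamma\tau + d_\gamma| \le (y/t)^{1/2}$. For a coset other than $\Gamma_\infty$, we
may take $c_\gamma \ge 1$. There are at most $(yt)^{-1/2}$ choices of $c_\gamma$,
and then at most $3(y/t)^{1/2}$ choices of $d_\gamma$. Thus $|\CS(\tau)| \le 1 + 3/t$.

For distinct $\gamma, \gamma' \in \CS(\tau)$, the lower left entry of
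$\gamma'\gamma^{-1}$ is nonzero. Its absolute value is
\[
  |c_{\gamma'} d_\gamma - c_\gamma d_{\gamma'}|
  = \frac{1}{y} \left| \im\big( (c_{\gamma'}\tau + d_{\gamma'})
  (c_\gamma\bar{\tau} + d_\gamma) \big) \right| \le \frac{1}{t}.
\]
Hence $|\la \rho(\gamma)^{-1}v, \rho(\gamma')^{-1}v \ra| \le \delta/t$ by
Proposition \ref{prop:decay}. By \eqref{eq:bessel}, the sum in \eqref{eq:unfold} is
at most $(1 + 3\delta t^{-2})|\Phi(\tau)|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poles}]
Set $t = (64Kn)^{-2}$, and suppose $\delta \le t^2/3$. Then
\[
  K n \delta\, t^{-3/4} \le \frac{t^{3/4}}{192} < \frac{1}{2}.
\]
So $|B(y)| \ge \alpha/2$ for $t \le y \le 1$ by Lemma \ref{lem:constant}.
Since $|\la \Phi, v \ra| \ge |g|$, the Cauchy-Schwarz inequality gives
$\int_0^1 |\la \Phi, v \ra|^2 dx \ge \alpha^2/4$ for these $y$. As $w \le 1/2$, we have
\[
  I(t) \ge \frac{\alpha^2}{4}\, t\, (2t)^{w-2}
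  \ge \frac{\alpha^2}{16}\, t^{-1/2} = 4Kn\alpha^2.
\]
On the other hand, $I(t) \le 2Kn\alpha^2$ by Lemmas \ref{lem:norm} and \ref{lem:upper}.
This is a contradiction. Therefore, $A_1 N^{-1/5} > t^2/3$, that is,
$N < (3A_1)^5 (64Kn)^{20}$.
\end{proof}

\section{Finiteness theorems}\label{sec:finiteness}

We now apply Theorem \ref{thm:poles} to a strongly rational vertex operator algebra $V$,
in the notation of Section \ref{subsec:characters}. Recall that $M^i$ is light if
$h_i < (c-1)/24$, and that $\ell(V)$ counts the distinct weights of light modules.
Thus $\ell(V) \ge 1$ if and only if $\tc > 1$.

Decompose $\C^r$ into an orthogonal sum of irreducible subrepresentations
$(\rho_s, E_s)$ of $\rho_V$, and write
\begin{equation}\label{eq:decomposition}
  X_V = \sum_s X_s, \qquad X_s : \HH \to E_s.
\end{equation}
Let $N_s$ be the level of $\rho_s$. For $w \in \{0,1/2\}$, the function $\eta^{2w}X_s$
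is a weakly holomorphic form of type $(w,\rho_s)$. Each of its polar exponents is a
polar exponent of $\eta^{2w}X_V$.

\subsection{Denominators of conformal weights}\label{subsec:denominators}

We first take $w = 1/2$.

\begin{theorem}\label{thm:denominator}
For each $C > 1$, there is a constant $A(C)$ such that the following assertions hold for
every strongly rational vertex operator algebra $V$ with $1 < \tc \le C$.

\textup{(1)} If $M^i$ is light, then the denominator of $h_i - c/24$ is at most
$A(C)\,\ell(V)^{20}$. In particular, this bound holds for the denominator of $\tc/24$.

\textup{(2)} If $V$ is positive, then the denominator of $h_i - c/24$ is at most
$A(C)\,\ell(V)^{20}$ for every irreducible module $M^i$.
\end{theorem}

\begin{proof}
The exponents of $\eta\chi_i$ lie in $h_i - (c-1)/24 + \Z_{\ge 0}$, and they are at
least $-(C-1)/24$. Hence $\eta X_V$ has at most $C\ell(V)$ polar exponents.
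Call $s$ polar if $\eta X_s$ has a polar exponent. By Theorem \ref{thm:poles}, we have
\[
  N_s \le A(C)\,\ell(V)^{20} \quad \text{for polar} \ s,
  \qquad \text{where} \ A(C) = A_0\, e^{7\pi C} C^{20}.
\]

Suppose the $i$-th coordinate $f$ of $X_s$ is nonzero for some polar $s$.
Since $\rho_V(T)$ is diagonal, $f(\tau+1) = \ee(h_i - c/24) f(\tau)$.
We also have $f(\tau + N_s) = f(\tau)$. So the denominator of $h_i - c/24$
divides $N_s$, and the bound holds.

Suppose there is no such $s$. Then $\chi_i$ is the $i$-th coordinate of
$X' = \sum X_s$, the sum being taken over the $s$ which are not polar.
All exponents of $X'$ are at least $-1/24$, and $X'(-1/\tau) = \rho_V(S)X'(\tau)$.
Thus neither $\chi_i(\tau)$ nor $\chi_i(-1/\tau)$ involves a power $q^\lm$ with
$\lm < -1/24$. This is impossible if $M^i$ is light. It is also impossible if $V$ is
positive, since then $c > 1$ and the coefficient of $q^{-c/24}$ in
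$\chi_i(-1/\tau) = \sum_j S_{ij}\chi_j(\tau)$ is $S_{i0} > 0$.
\end{proof}

\begin{corollary}\label{cor:charges}
Let $V^{(1)}, V^{(2)}, \ldots$ be strongly rational vertex operator algebras whose
effective central charges are distinct, bounded, and greater than $1$.
Then $\ell(V^{(m)}) \to \infty$.
\end{corollary}

\begin{proof}
A bounded interval contains only finitely many rational numbers with bounded denominator.
\end{proof}

\subsection{Finiteness of genera}\label{subsec:genera}

We are ready to prove the main theorem.

\begin{theorem}\label{thm:main}
Let $C > 1$ and $n \ge 1$. As $V$ runs over the positive strongly rational vertex
operator algebras with $1 < c \le C$ and $\ell(V) \le n$, the central charge $c$
takes only finitely many values, and the modular tensor category $\CC(V)$ runs over only
finitely many equivalence classes. In particular, the number of irreducible
$V$-modules is bounded in terms of $C$ and $n$.
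\end{theorem}

\begin{proof}
Let $N$ be the least common multiple of the positive integers up to $A(C)n^{20}$.
By (2) of Theorem \ref{thm:denominator}, we have $\rho_V(T)^N = 1$. In particular,
$Nc/24 \in \Z$, so $c$ takes finitely many values. We fix one of them.
By Lemma \ref{lem:level}, $\Gamma(N) \subset \Ker\rho_V$. Hence
$\chi_0 \in \CL(N, C/24)$.

Let $\Lambda \subset \C$ be the set of the coefficients of $q^{-c/24}$ in $f(-1/\tau)$
for $f \in \CL(N,C/24)$. It is a finitely generated group by Lemma \ref{lem:lattice},
and it does not depend on $V$. The algebraic numbers in $\Lambda$ form a subgroup,
which is again finitely generated. So there are positive integers $m$ and $d$ such that
$m\xi$ is an algebraic integer of degree at most $d$ for every algebraic
$\xi \in \Lambda$.

Since $V$ is positive, the coefficient of $q^{-c/24}$ in $\chi_0(-1/\tau)$ is $S_{00}$.
Thus $S_{00} \in \Lambda$. The norm of $mS_{00}$ is a nonzero integer, and every conjugate
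of $S_{00}$ has absolute value at most $1$ by (3) of Section \ref{subsec:characters}.
Therefore, $1 \le m^d S_{00}$. Now \eqref{eq:rank} gives $r \le m^{2d}$, and the
theorem follows from (5) of Section \ref{subsec:characters}.
\end{proof}

The case $n = 1$ and the case $C = 25$ are worth stating separately. In the second, the
weights less than $1$ correspond to the relevant scalar primary fields of the diagonal
conformal field theory.

\begin{corollary}\label{cor:gap}
\textup{(1)} For each $C$, there are only finitely many genera of positive strongly
rational vertex operator algebras with $1 < c \le C$ such that $h_i \ge (c-1)/24$ for
all $i \ne 0$.

\textup{(2)} For each $n$, there are only finitely many genera of positive strongly
rational vertex operator algebras with $1 < c \le 25$ whose irreducible modules have
at most $n$ distinct conformal weights less than $1$.
\end{corollary}

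\subsection{Finiteness of characters}\label{subsec:finite_characters}

Next, we take $w = 0$, and we make no assumption of positivity. Let $\nu(V)$ be the
dimension of the sum of the weight spaces of weight at most $c/24$ in
$M^0 \oplus \cdots \oplus M^{r-1}$.

\begin{theorem}\label{thm:characters}
Let $C > 0$ and $n \ge 1$. As $V$ runs over the strongly rational vertex operator
algebras with $\tc \le C$ and $\nu(V) \le n$, there are only finitely many possibilities
for the vector $X_V$ of irreducible characters, for the central charge, and for the
equivalence class of $\CC(V)$.
\end{theorem}

\begin{proof}
The function $X_V$ has at most $n$ polar exponents, all of which are at least $-C/24$.
Consider $X_s$ in \eqref{eq:decomposition}. If it has a polar exponent, then $N_s$ is
bounded in terms of $C$ and $n$ by Theorem \ref{thm:poles}. Otherwise, its coordinates
are holomorphic functions on a compact modular curve, so $X_s$ is constant.
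Hence there is an $N$, depending only on $C$ and $n$, such that $X_V$ is
$\Gamma(N)$-invariant. Then $\chi_i \in \CL(N,C/24)$ for all $i$.

For $f \in \CM(N,C/24)$, write $f(\gamma\tau) = \sum_\lm f_\gamma(\lm) q^\lm$, and set
\[
  Q(f) = \sum_{\gamma \in \Gamma(N) \backslash \Gamma}\ \sum_{\lm \le 0}
  |f_\gamma(\lm)|^2.
\]
If $Q(f) = 0$, then $f$ vanishes at all cusps, so $f = 0$. Thus $Q$ is a positive
definite Hermitian form. Let $X_V = \sum_\lm a(\lm) q^\lm$. Since $\rho_V$ is unitary,
\[
  \sum_{i=0}^{r-1} Q(\chi_i)
  = |SL_2(\Z/N\Z)| \sum_{\lm \le 0} |a(\lm)|^2 \le N^3 n^2.
\]
Each $\chi_i$ is a nonzero element of the discrete group $\CL(N,C/24)$. So it lies in a
finite set, and $Q(\chi_i)$ is bounded from below by a positive constant. Hence $r$ is
bounded, and $X_V$ has finitely many possibilities. The leading exponent of $\chi_0$
determines $c$. The last assertion follows from (5) of Section \ref{subsec:characters}.
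\end{proof}

Let $Z_V(\tau) = \sum_i |\chi_i(\tau)|^2$ be the diagonal partition function.

\begin{corollary}\label{cor:height}
For each real number $Z$, the strongly rational vertex operator algebras $V$ with
$Z_V(\sqrt{-1}) \le Z$ give only finitely many genera and finitely many vectors $X_V$.
\end{corollary}

\begin{proof}
A state of weight $h$ in $M^i$ contributes $e^{-2\pi(h - c/24)}$ to $\chi_i(\sqrt{-1})$.
Hence $e^{\pi\tc/6} \le Z$. Moreover, if $\nu_i$ is the contribution of $M^i$ to $\nu(V)$,
then $\nu(V) \le \sum_i \nu_i^2 \le Z$. Thus Theorem \ref{thm:characters} applies.
\end{proof}

In particular, a sequence of distinct diagonal rational partition functions never
converges. This is special to diagonal theories: the partition functions of the free
boson on a circle vary continuously with the radius, and the rational ones are dense
among them.

\section{Examples}\label{sec:examples}

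We conclude with three classes of examples. The second one shows to what extent the
hypotheses and the exponent are necessary.

\subsection{Parafermion vertex operator algebras}\label{subsec:parafermion}

Let $V = K(\mathfrak{sl}_2,k)$ with $k \ge 5$, so that $1 < c < 2$ and
\[
  \frac{c-1}{24} = \frac{k-4}{24(k+2)}.
\]
We follow the notation of \cite[Section 2.4]{LY}. The irreducible modules are
$M^{i,j}$ for $0 \le j < i \le k$, and $V = M^{k,0}$. With $a = i-j$ and $b = j$, the
formula for their conformal weights reads
\[
  h(M^{i,j}) = \frac{k(a+b) - (a-b)^2 + 2kab}{2k(k+2)}.
\]
The numerator is at least $2k$ if $ab > 0$, and it equals $a(k-a)$ if $b = 0$.
Thus $V$ is positive, and the least nonzero weight is
$h(M^{1,0}) = (k-1)/(2k(k+2))$. It is less than $(c-1)/24$ if and only if
$k^2 - 16k + 12 > 0$. Hence $\ell(V) = 1$ exactly for $5 \le k \le 15$, in accordance
with (1) of Corollary \ref{cor:gap}. The $\sigma$-type module $M^{2j,j}$ is light if and
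only if $24j(j+1) < k-4$. So these modules alone make $\ell(V)$ tend to infinity with $k$.

More generally, suppose an automorphism of the fusion algebra of a strongly rational
vertex operator algebra multiplies each irreducible module by a root of unity, as
the $\Z_k$ symmetry does. The roots of unity which occur form a group, so the order
of the automorphism is at most $r$. By Theorem \ref{thm:main}, for positive algebras
with $1 < c \le C$, such symmetries can have large order only if $\ell(V)$ is large.

\subsection{Rank one lattices}\label{subsec:lattices}

Let $L_m = \sqrt{2m}\,\Z$. The lattice vertex operator algebra $V_{L_m}$ is positive with
$c = 1$. It has $2m$ irreducible modules, with weights $j^2/4m$ for $-m < j \le m$.
None of them is light. Hence the condition $c > 1$ cannot be dropped from
Theorem \ref{thm:main}.

Let $V = L(1/2,0) \otimes V_{L_m}$ with $m$ odd. Then $c = 3/2$, and the light weights
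are the numbers $j^2/4m < 1/48$. So $\ell(V) \le \sqrt{m/12} + 1$. For the module of
weight $h = 1/4m$, the number $h - c/24 = (4-m)/16m$ has denominator $16m$.
Therefore, the exponent $20$ in Theorem \ref{thm:denominator} cannot be replaced by a
number less than $2$.

\subsection{Orbifolds of holomorphic vertex operator algebras}\label{subsec:orbifolds}

Let $V$ be a holomorphic strongly rational vertex operator algebra with $c > 1$, and let
$G$ be a finite group of automorphisms of $V$. We assume that $V^G$ is strongly
rational. This is known for solvable $G$ \cite{CM}, and a proof for all $G$ is given
in \cite{Riesen}. For $g \in G$, let $V(g)$ be the irreducible $g$-twisted $V$-module
\cite{DLM}.

\begin{proposition}\label{prop:orbifold}
Suppose $c \le C$, and $V(g)$ has positive conformal weight for all $g \ne 1$.
If $L(0)$ has at most $n$ distinct eigenvalues less than $(c-1)/24$ on
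$\bigoplus_{g \in G} V(g)$, then $|G|$ is bounded in terms of $C$ and $n$.
\end{proposition}

\begin{proof}
Every irreducible $V^G$-module occurs in some $V(g)$ \cite[Theorem 3.3]{DRX}.
Thus $V^G$ is positive and $\ell(V^G) \le n$. The global dimension of $\CC(V^G)$ is
$|G|^2$ \cite{DRX}, and it takes finitely many values by Theorem \ref{thm:main}.
\end{proof}

\begin{remark}\label{rmk:limit}
To lower the threshold in Theorem \ref{thm:main} to $(c-2)/24$ by the same method, one
would multiply the characters by $\eta^2$ and work in weight $1$. There the eigenvalue
$1/4$ of the holomorphic forms is the bottom of the continuous spectrum, so
Theorem \ref{thm:gap} has no analogue. Whether Theorem \ref{thm:main} holds with an
arbitrary positive threshold remains open.
\end{remark}

\end{document}
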